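\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\renewcommand{\hat}[1]{\widehat{#1}}
\renewcommand{\Pr}{\mathbb{P}}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Span}{Span}

\begin{document}

\title{Probabilistic existence of integral coordinates for lattices}
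\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every integral lattice of rank $n$ embeds in a cubic lattice $\Z^k$ once its inner product is multiplied by any integer $s\ge Cn\log^{14}(2n)$. One may take $k\le Cn\log^4(2n)$. Both bounds are optimal up to the logarithmic factors. This determines the growth exponent in the $s$-integrability problem of Conway and Sloane: their function satisfies $\phi(s)=s^{1-o(1)}$, whereas the best published lower bound had order $\log^2 s$. We also show that an integral quadratic form in $n$ variables is a sum of squares of integral linear forms as soon as its minimum exceeds $n^{2+o(1)}$, where the exponent $2$ is optimal. The proof is probabilistic. It rests on a local limit theorem for a lattice random walk whose number of steps is only about the square root of its dimension.
\end{abstract}

\tableofcontents

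\section{Introduction}\label{sec:intro}

Let $L\subset\R^n$ be a lattice of rank $n$ which is \emph{integral}, meaning that the inner product of any two of its vectors is an integer. We ask when $L$ is isometric to a sublattice of $\Z^k$. The coordinates of such an embedding are vectors $v_1,\ldots,v_k$ of the dual lattice $L^*$, and the embedding is isometric exactly when
\begin{equation}\label{eq:problem}
  \|x\|^2=\sum_{i=1}^k\ip{v_i,x}^2\quad\text{for all $x\in L$,}
  \qquad\text{or equivalently,}\qquad \sum_{i=1}^k v_iv_i^t=I.
\end{equation}
In the language of quadratic forms, we wish to write a positive definite form with integer matrix as a sum of squares of integral linear forms. The question goes back to Mordell and Ko in the 1930s. A solution always exists when $n\le 5$, but there is none for the root lattice $E_6$ (see \cite{BCIL} for the history).

Our main theorem, Theorem~\ref{thm:main}, states that \eqref{eq:problem} has a solution whenever every sublattice of $L$, of every rank $r$, has Gram determinant at least $T^r$, where $T$ is $n$ times a power of $\log n$. We apply it to two problems, described in the next two subsections. In both, the published bounds are exponential in $\sqrt n$, and we obtain the correct power of $n$.

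The method comes from the work of Kuperberg, Lovett and Peled \cite{KLP} on designs and $t$-wise permutations. They regard a system of exact equations as the event that a high-dimensional lattice random walk ends at a prescribed point. They then show by Fourier analysis that this very unlikely event has positive probability. Here the steps of the walk are the matrices $v_iv_i^t$. The new difficulty is that the walk lives in dimension $n(n+1)/2$, while we can afford only $n^{1+o(1)}$ steps.

\subsection{$s$-integrable lattices}

Following Conway and Sloane \cite{CS}, an integral lattice $L$ is called \emph{$s$-integrable}, for a positive integer $s$, if $\sqrt s\,L$ is isometric to a sublattice of some $\Z^k$. They defined $\phi(s)$ to be the smallest rank of an integral lattice which is not $s$-integrable. Thus $\phi(1)=6$. They proved that $\phi(2)=12$ and $\phi(3)=14$, and that for large $s$,
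\begin{equation}\label{eq:CS}
  (2+o(1))\frac{\log\log s}{\log\log\log s}\le\phi(s)\le(2\pi e+o(1))\,s.
\end{equation}
Kim and Oh \cite{KimOh} improved the lower bound to a roughly logarithmic one. Beli, Chan, Icaza and Liu \cite{BCIL} raised it to a multiple of $\log^2s$, which corresponds to a scale $s=e^{O(\sqrt n)}$ in rank $n$. This is the best published bound that we know of. We show that a nearly linear scale suffices.

\begin{thm}[Existence of integral coordinates]\label{thm:integrable}
There is a constant $C>0$ with the following property. For every integral lattice $L$ of rank $n\ge1$ and every integer $s\ge Cn\log^{14}(2n)$, the lattice $\sqrt s\,L$ is isometric to a sublattice of $\Z^k$ for some $k\le Cn\log^4(2n)$.
\end{thm}

It follows that the upper bound in \eqref{eq:CS} is correct up to a power of $\log s$.

\begin{cor}[Growth of $\phi$]\label{cor:phi}
There is a constant $c>0$ such that $\phi(s)\ge cs/\log^{14}(2s)$ for all $s\ge 1$. In particular, $\log\phi(s)/\log s\to1$ as $s\to\infty$.
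\end{cor}

\subsection{Quadratic forms with large minimum}

By an integral quadratic form we mean a form $f(x)=x^tAx$ with $A$ a symmetric integer matrix. If $f$ is positive definite, its \emph{minimum} is its least value on $\Z^n\setminus\{0\}$. A theorem of Hsia, Kitaoka and Kneser \cite{HKK} implies that $f$ is a sum of squares of integral linear forms once its minimum is large enough in terms of $n$. The reduction theory developed in \cite{BCIL} shows that a minimum of size $e^{O(\sqrt n)}$ is enough. We determine the threshold up to logarithmic factors.

\begin{thm}[Forms with large minimum]\label{thm:minimum}
There are constants $C,c>0$ such that the following holds.
\begin{enumerate}
\item Every positive definite integral form in $n$ variables with minimum at least $Cn^2\log^{14}(2n)$ is a sum of squares of integral linear forms.
\item For all large $n$, some positive definite integral form in $n$ variables with minimum at least $cn^2$ is not such a sum.
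\end{enumerate}
\end{thm}

The second part uses the same examples as the upper bound in \eqref{eq:CS}, and we include it only for comparison. We have not tried to optimize the powers of the logarithm.

\subsection{Proof overview}\label{sec:overview}

Rescale $L$ suitably and let $v_1,\ldots,v_N$ be independent samples from a discrete Gaussian distribution on $L^*$. The matrix $X=\sum_i v_iv_i^t$ lies in a lattice $\Lambda$ of symmetric matrices, and we would like it to equal a given multiple of the identity with positive probability.

With $N=n^{1+o(1)}$ steps the law of $X$ is far from Gaussian. We compare it instead with the Wishart distribution, which is the law of the same sum for continuous Gaussian vectors. Our local limit theorem says that $\Pr[X=W]$, as a function of $W\in\Lambda$, is close in $\ell_2$ to a multiple of the Wishart density.

The main work is to bound the Fourier transform of $X$ away from its periods. The main term can be as small as $e^{-cn^2\log n}$, while a single frequency may save only a factor $e^{-cN}$, so a uniform bound is of no use. We bound the Fourier transform at each frequency by the Gaussian mass of a symplectic lattice of rank $2n$. The reverse Minkowski theorem \cite{RS} shows that this mass is governed by one isotropic sublattice. The loss in this step is exponential only in the amount by which the rank of that sublattice falls short of $n$. We can then sum over all isotropic sublattices and integrate over all frequencies.

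An $\ell_2$ estimate shows that \emph{most} matrices are attained, but says nothing about a prescribed one. We therefore use two walks, and look for a matrix $E$ such that the appropriate multiples of $I+E$ and $I-E$ are both attained. This would be immediate if the Wishart distribution were nearly symmetric about its mean, but for our values of $N$ it is strongly skewed. We remove the skewness by making the covariance of the steps random. The inverse covariance is taken to be a combination of $O(\log n)$ independent Wishart matrices, with coefficients of both signs. The coefficients are chosen so that the odd Taylor terms of the resulting log-density cancel up to order $\log n$.

\subsection{Related work}

The theorems of \cite{KLP} require the number of steps to exceed a power of the dimension, so we use their strategy but not their statements. Aggarwal and Regev \cite{AR} applied an idea from the same work to \emph{linear} combinations of discrete Gaussian vectors. De Launey and Levin \cite{dLL} studied the walk with steps $vv^t$, for sign vectors $v$, in order to count partial Hadamard matrices, and Davis \cite{Davis} carried this down to about $n^3$ steps. This is also the order at which the Wishart distribution ceases to be approximately Gaussian \cite{BDER,JL}. For fixed $n$, representations of one form by another have been counted with the circle method; see Dietmann and Harvey \cite{DH} and the references there.

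Several of our tools are borrowed. Bounding a theta sum by determinants of sublattices of an associated symplectic lattice is a known technique; see Buterus, G\"otze, Hille and Margulis \cite{BGHM} and, for systems of forms, Kim and Yeon \cite{KY}. The extremal sublattices that we select are members of the canonical filtration of Stuhler and Grayson \cite{Grayson}. Our sum over isotropic sublattices is an Eisenstein series, and we integrate it by the usual unfolding. The recursion for the resulting matrix integrals is Hua's \cite{Hua}. The one deep result on which the existence proof depends is the theorem of Regev and Stephens-Davidowitz \cite{RS}, quoted below as Theorem~\ref{thm:RS}.

\subsection{Paper organization}

Section~\ref{sec:framework} fixes notation and states the main theorem. Section~\ref{sec:applications} derives Theorems~\ref{thm:integrable} and~\ref{thm:minimum} from it. Section~\ref{sec:proof} proves the local limit theorem and then the main theorem. Some remaining questions are collected in Section~\ref{sec:summary}.

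\section{General framework}\label{sec:framework}

\paragraph{Lattices.} For a lattice $M$ we write $\det M$ for its covolume in its real span, with $\det\{0\}=1$. The Gram determinant is thus $(\det M)^2$. The dual lattice $M^*$ is taken inside the same span. A sublattice $M\subset L$ is \emph{primitive} if $M=L\cap\Span(M)$. In that case we identify $L/M$ with the orthogonal projection of $L$ to $M^\perp$. The projection of $L^*$ to $\Span(M)$ is then $M^*$, and
\begin{equation}\label{eq:duality}
  \det L=\det M\cdot\det(L/M),\qquad (L/M)^*=L^*\cap M^\perp .
\end{equation}
By Minkowski's second theorem, a lattice $M$ of rank $k$ contains linearly independent vectors $x_1,\ldots,x_k$ with
\begin{equation}\label{eq:minkowski}
  \|x_1\|\cdots\|x_k\|\le k^{k/2}\det M.
\end{equation}
In particular, a lattice has only finitely many sublattices of determinant below a given bound.

\paragraph{Sparsity.} Our hypothesis is that $L$ has no dense sublattices.

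\begin{dfn}
A lattice $L$ is \emph{$\sigma$-sparse} if $\det M\ge\sigma^{\rk M}$ for every sublattice $M\subset L$.
\end{dfn}

It is enough to check this for primitive $M$. Sparsity is preserved by extensions.

\begin{claim}\label{cl:extension}
If $M\subset L$ is primitive and both $M$ and $L/M$ are $\sigma$-sparse, then so is $L$.
\end{claim}
\begin{proof}
Let $M'\subset L$ be a sublattice and let $M''$ be its image in $L/M$. The natural bijection $M'/(M'\cap M)\to M''$ is an orthogonal projection. Hence $\det M'\ge\det(M'\cap M)\det M''\ge\sigma^{\rk M'}$.
\end{proof}

\begin{thm}[Main Theorem]\label{thm:main}
There is an $n_0$ such that the following holds for $n\ge n_0$. Put
\begin{equation}\label{eq:TN}
  T:=\lceil n\log^{14}n\rceil,\qquad N:=\lceil n\log^4n\rceil,
\end{equation}
and let $L$ be a $\sqrt T$-sparse integral lattice of rank $n$.
\begin{enumerate}
\item If $\det L\le(2T)^{n/2}$, then $L$ is isometric to a sublattice of $\Z^{2N}$.
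\item In every case, $L$ is isometric to a sublattice of $\Z^k$ for some $k$.
\end{enumerate}
\end{thm}

\section{Applications}\label{sec:applications}

\subsection{$s$-integrable lattices}

We first pass to a unimodular lattice by a standard gluing construction, a version of Zarhin's trick.

\begin{claim}\label{cl:unimodular}
An integral lattice $L$ of rank $n$ embeds in an integral lattice of rank $8n$ and determinant~$1$.
\end{claim}
\begin{proof}
Let $d:=[L^*:L]=(\det L)^2$. Multiplication by an integer quaternion of norm $d-1$ gives a $4\times4$ integer matrix $Q$ with $Q^tQ=(d-1)I$. Let $U$ be generated by $L^8$ and the vectors $(x,Qx)$ with $x\in(L^*)^4$. Two such vectors have inner product $d\ip{x,x'}$, which is an integer since $dL^*\subset L$. They also pair integrally with $L^8$. So $U$ is integral, and $[U:L^8]=d^4=\det(L^8)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integrable}]
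By Claim~\ref{cl:unimodular}, after adding copies of $\Z$ we may embed $L$ in an integral lattice $U$ of determinant $1$ and rank $\max(8n,n_0)$. Let $T$ and $N$ be given by \eqref{eq:TN} for this rank. Every sublattice of $U$ has a positive integer Gram determinant, so $U$ is $1$-sparse. The first part of Theorem~\ref{thm:main} therefore embeds $\sqrt{s_0}\,U$ in $\Z^{2N}$ for every integer $s_0\in[T,2T]$.

Any integer $s\ge T$ can be written as $s=s_0+T(a_1^2+a_2^2+a_3^2+a_4^2)$ with integers $a_i$ and $s_0\in[T,2T]$. Adding the five corresponding identities \eqref{eq:problem} embeds $\sqrt s\,U$ in $\Z^{10N}$.
\end{proof}

Corollary~\ref{cor:phi} follows from Theorem~\ref{thm:integrable} and the upper bound in \eqref{eq:CS}.

\subsection{Quadratic forms with large minimum}

\begin{proof}[Proof of Theorem~\ref{thm:minimum}]
Let $L$ be a lattice whose Gram matrix is the matrix of the form, and let $\mu$ be the minimum. By \eqref{eq:minkowski}, $L$ is $\sqrt{\mu/n}$-sparse. For $n\ge n_0$ the first assertion now follows from Theorem~\ref{thm:main}. For $n<n_0$ we apply that theorem to $L\oplus\sqrt\mu\,\Z^{n_0-n}$, with a larger constant $C$.

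By the Conway--Thompson theorem \cite[Chapter II]{MH}, there are lattices $U=U^*$ of rank $n$ whose nonzero vectors have squared length at least an integer $\mu\ge(1-o(1))n/(2\pi e)$. The form $(\mu-1)\|x\|^2$ on $U$ has minimum at least $\mu(\mu-1)$. Suppose that it equals $\sum_i\ip{v_i,x}^2$ with nonzero $v_i\in U^*=U$. Taking $x=v_1$ gives $\|v_1\|^2\le\mu-1$, a contradiction.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

Throughout this section $n$ exceeds a large universal constant, and $\ell:=\log n$. Constants in $O(\cdot)$ are universal, and $o(\cdot)$ refers to $n\to\infty$. For a matrix, $\|\cdot\|$ is the operator norm. We write $\Sym_r$ for the real symmetric $r\times r$ matrices, with the measure $\prod_{i\le j}dW_{ij}$. The map $W\mapsto GWG^t$ multiplies this measure by $|\det G|^{r+1}$.

\subsection{Local limit theorem statement}

Let $L\subset\R^n$ be a lattice of rank $n$, not necessarily integral. Let $v_1,\ldots,v_N$ be independent random vectors in $L^*$, with $\Pr[v_i=v]$ proportional to $e^{-\pi\|v\|^2}$. Define
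\[
  X:=\sum_{i=1}^Nv_iv_i^t,\qquad \Lambda:=\{W\in\Sym_n:\ip{x,Wy}\in\Z\text{ for all }x,y\in L\}.
\]
Then $X\in\Lambda$, and $\Lambda$ has covolume $\det\Lambda=(\det L)^{-(n+1)}$. If the $v_i$ instead had density $e^{-\pi\|v\|^2}$ on $\R^n$, the sum would have the Wishart density
\[
  p(W)=c_{n,N}(\det W)^{(N-n-1)/2}e^{-\pi\tr W}
\]
on positive definite matrices, with $p(W)=0$ elsewhere.

\begin{thm}[Local limit theorem]\label{thm:LLT}
Let $n\ell^2\le N\le n^2$ and $\sigma\ge\ell^5$. Suppose that $L$ is $\sigma$-sparse and that $\det L\le(3\sigma)^n$. Then
\begin{equation}\label{eq:LLT}
  \sum_{W\in\Lambda}\big(\Pr[X=W]-\det\Lambda\cdot p(W)\big)^2\le\frac1N\sum_{W\in\Lambda}\big(\det\Lambda\cdot p(W)\big)^2
\end{equation}
and
\begin{equation}\label{eq:riemann}
  \Big|\det\Lambda\sum_{W\in\Lambda}p(W)^2-\int_{\Sym_n}p^2\Big|\le e^{-N}\int_{\Sym_n}p^2 .
\end{equation}
\end{thm}

The proof occupies Subsections~\ref{sec:fourier} to~\ref{sec:LLTproof}, where we assume these hypotheses. We often use that $N^n=e^{o(N)}$.

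\subsection{Fourier analysis}\label{sec:fourier}

For $H\in\Sym_n$ define
\[
  \vartheta(H):=\sum_{v\in L^*}e^{-\pi\|v\|^2+\pi i\ip{v,Hv}},\qquad\psi(H):=\frac{\vartheta(H)}{\vartheta(0)},\qquad
  \hat X(H):=\Ex e^{\pi i\tr(HX)}=\psi(H)^N .
\]
Two lattices of frequencies play a role:
\[
  \Delta:=\{B\in\Sym_n:BL^*\subset L\},\qquad\Delta_0:=\{B\in\Delta:\ip{v,Bv}\in2\Z\text{ for all }v\in L^*\}.
\]
In a basis of $L^*$ these are the symmetric integer matrices, and those among them with even diagonal. Thus $[\Delta:\Delta_0]=2^n$, and $\Delta_0$ is the annihilator of $\Lambda$ for the pairing $e^{\pi i\tr(HW)}$. So $\hat X$ is a function on the torus $\TT:=\Sym_n/\Delta_0$, and $\vol(\TT)=2^n(\det L)^{n+1}$.

Recall the matrix gamma integral \cite{Muirhead}. For real $\alpha>(n-1)/2$ and a complex symmetric matrix $Y$ with positive definite real part,
\begin{equation}\label{eq:gamma}
  \int_{W\succ0}(\det W)^{\alpha-(n+1)/2}e^{-\tr(YW)}\,dW=c(n,\alpha)(\det Y)^{-\alpha},
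\end{equation}
where the power is continued analytically from real $Y$. It gives
\[
  \hat p(H):=\int p(W)e^{\pi i\tr(HW)}dW=\det(I-iH)^{-N/2}.
\]
By Plancherel's theorem,
\begin{equation}\label{eq:K}
  K:=\int_{\Sym_n}|\hat p|^2=\int_{\Sym_n}\det(I+H^2)^{-N/2}\,dH=2^n\int_{\Sym_n}p^2 .
\end{equation}
All error terms will be compared with $K$. We first note that the points of $\Delta$ are far apart.

\begin{claim}\label{cl:separated}
Let $B\in\Delta$ have rank $k\ge1$ and nonzero eigenvalues $b_1,\ldots,b_k$, and let $P:=L\cap B\R^n$. Then $P$ has rank $k$ and $|b_1\cdots b_k|\ge(\det P)^2$. In particular $\|B\|\ge\sigma^2$.
\end{claim}
\begin{proof}
The range of $B$ is spanned by $BL^*\subset L$, so it equals $\Span(P)$. As $B$ vanishes on $P^\perp$, we have $BP^*=BL^*\subset P$. Thus $|b_1\cdots b_k|\det P^*\ge\det P$. Finally, $\det P\ge\sigma^k$.
\end{proof}

Let $\B:=\{H\in\Sym_n:\|H\|\le2\}$. By the claim, the translates $B+\B$ with $B\in\Delta$ are disjoint. Their images form $2^n$ disjoint subsets of $\TT$, one of which we identify with $\B$. Let $\FF\subset\TT$ be the complement of their union. Theorem~\ref{thm:LLT} will follow from three lemmas.

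\begin{lemma}[The Fourier transform near $\Delta$]\label{lem:near}
Let $H\in\B$. Then $\hat X(H)=(1+O(N^{-2}))\hat p(H)$, and $|\hat X(B+H)|\le e^{-N}|\hat p(H)|$ for every $B\in\Delta\setminus\Delta_0$.
\end{lemma}

\begin{lemma}[Discretizing the Wishart density]\label{lem:discretize}
The estimate \eqref{eq:riemann} holds. Moreover, for $H\in\B$,
\[
  \sum_{B\in\Delta\setminus\{0\}}|\hat p(B+H)|\le e^{-N}|\hat p(H)| .
\]
\end{lemma}

\begin{lemma}[The Fourier transform far from $\Delta$]\label{lem:far}
We have $\int_\FF|\hat X|^2\le e^{-N/5}K$.
\end{lemma}

\subsection{Auxiliary estimates}

\paragraph{Gaussian mass.} For a lattice $M$ and $s>0$ put $\rho_s(M):=\sum_{x\in M}e^{-\pi\|x\|^2/s^2}$. Let $M$ have rank $k$, let $M'\subset M$ be primitive and let $a\ge1$. Poisson summation gives the standard relations
\begin{equation}\label{eq:rho}
  \rho_s(M)=\frac{s^k}{\det M}\,\rho_{1/s}(M^*),\qquad\rho_{as}(M)\le a^k\rho_s(M),\qquad\rho_s(M)\le\rho_s(M')\rho_s(M/M').
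\end{equation}

\begin{thm}[Reverse Minkowski theorem {\cite[Theorem 1.2]{RS}}]\label{thm:RS}
If $M$ is a $1$-sparse lattice of rank $k$, then $\rho_{1/t}(M)\le3/2$ for $t=10(\log k+2)$.
\end{thm}

Fix $\tau:=10(\log(2n)+2)=O(\ell)$. We use the theorem in the following form.

\begin{cor}\label{cor:mass}
Let $M$ be a $\lambda$-sparse lattice of rank $k\le2n$, let $s>0$ and put $u:=\lambda/(s\tau)$. If $u\ge1$ then $\rho_s(M)\le1+2^{-u^2}$. If $u\le1$ then $\rho_s(M)\le\frac32u^{-k}$.
\end{cor}
\begin{proof}
The case $u=1$ follows from Theorem~\ref{thm:RS} by scaling. For $u>1$ each term with $x\ne0$ is raised to the power $u^2$, and $\sum a_x^{u^2}\le(\sum a_x)^{u^2}$. For $u<1$ use the second relation in \eqref{eq:rho}.
\end{proof}

\paragraph{Counting sublattices.}

\begin{claim}\label{cl:count}
For $0\le m\le n$ and $s\ge n+1$, the sum of $(\det P)^{-s}$ over the primitive sublattices $P\subset L$ of rank $m$ is at most $(N^n\sigma^{-s})^m$.
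\end{claim}
\begin{proof}
Rescale so that $\sigma=1$. Nonzero vectors of $L$ then have length at least $1$, so at most $(3R)^n$ of them have length at most $R$, for $R\ge1$. Partial summation gives $\sum_{x\ne0}\|x\|^{-(n+1)}\le(n+1)3^n$. Each $P$ is determined by vectors $x_1,\ldots,x_m$ as in \eqref{eq:minkowski}. Since $\det P\ge1$,
\[
  (\det P)^{-s}\le(\det P)^{-(n+1)}\le m^{m(n+1)/2}\prod_i\|x_i\|^{-(n+1)} .
\]
Hence the sum is at most $(n^n(n+1)3^n)^m\le N^{nm}$.
\end{proof}

\paragraph{Matrix integrals.} We control operator norms by a net \cite[Chapter 4]{Vershynin}.

\begin{fact}\label{fact:net}
There is a set of at most $9^n$ unit vectors $u\in\R^n$ such that $\|H\|\le2\max_u|\ip{u,Hu}|$ for all $H\in\Sym_n$.
\end{fact}

Put $K_r(s):=\int_{\Sym_r}\det(I+S^2)^{-s/2}dS$, with $K_0(s):=1$. Thus $K=K_n(N)$.

\begin{claim}\label{cl:hua}
The following estimates hold.
\begin{enumerate}[(i)]
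\item $K_r(s)\le1$ for $r\le n$ and $s\ge N/4$.
\item Let $0\le k\le m\le n$ and $r=n-m$. With $U$ ranging over the real $k\times r$ matrices,
\[
  \int_{\Sym_r}\int\det(I+S^2+U^tU)^{-N/2}\,dU\,dS\le N^{mn/2}K .
\]
\item $\int_{\Sym_n\setminus\B}|\hat p|^2\le e^{-N/3}K$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $\beta_d(\alpha):=\int_{\R^d}(1+\|x\|^2)^{-\alpha}dx=\pi^{d/2}\Gamma(\alpha-d/2)/\Gamma(\alpha)$. For $d\le n$ and $N/10\le\alpha\le N$ we have $N^{-d/2}\le\beta_d(\alpha)\le1$. The upper bound follows from the formula, and the lower bound from $1+y\le e^y$.

Let $H\in\Sym_r$ have upper left block $S\in\Sym_{r-1}$ and last column $(b,c)$. Taking a Schur complement,
\[
  \det(I+H^2)^{1/2}=|\det(I+iH)|=\det(I+S^2)^{1/2}\,\big|1+ic+b^t(I+iS)^{-1}b\big| .
\]
The real part of the last complex number is $y:=1+b^t(I+S^2)^{-1}b$. Integrating the $(-s)$-th power of its modulus over $c$ gives $y^{1-s}\beta_1(s/2)$. Integrating next over $b$ we obtain
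\begin{equation}\label{eq:hua}
  \iint\det(I+H^2)^{-s/2}\,dc\,db=\beta_1(s/2)\,\beta_{r-1}(s-1)\det(I+S^2)^{-(s-1)/2}.
\end{equation}
For $N/4-n\le s\le N$ the product of the two $\beta$ factors lies in $[N^{-n/2},1]$. Iterating \eqref{eq:hua} proves (i) for $s=N/4$, and hence for all larger $s$. It also shows that $K\ge N^{-mn/2}K_{n-m}(N-m)$.

For a positive definite $r\times r$ matrix $G$ we have
\[
  \int_{\R^r}\det(G+uu^t)^{-s/2}du=\beta_r(s/2)(\det G)^{-(s-1)/2}.
\]
Integrating the rows of $U$ one at a time therefore bounds the integral in (ii) by $K_r(N-k)\le K_r(N-m)$. This proves (ii).

For (iii), let $H$ be random with density $|\hat p|^2/K$. By \eqref{eq:hua} and orthogonal invariance, $\ip{u,Hu}$ has density proportional to $(1+c^2)^{-(N-n+1)/2}$ for each unit vector $u$. Its modulus thus exceeds $1$ with probability at most $\pi\sqrt N\,2^{-(N-n-1)/2}$. Now apply Fact~\ref{fact:net}, noting that $\frac12\log2>\frac13$.
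\end{proof}

\subsection{Estimating the Fourier transform near $\Delta$}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
For $B\in\Delta$ the map $v\mapsto\ip{v,Bv}\bmod2$ is additive on $L^*$. Hence it equals $\ip{v,x}\bmod2$ for some $x\in L$, and $x\in2L$ exactly when $B\in\Delta_0$. By Poisson summation,
\[
  \vartheta(B+H)=\det L\cdot\det(I-iH)^{-1/2}\sum_{\xi\in L+x/2}e^{-\pi\xi^t(I-iH)^{-1}\xi}.
\]
The real part of $(I-iH)^{-1}$ is $(I+H^2)^{-1}\succeq\frac15I$. By Corollary~\ref{cor:mass}, the terms with $\xi\ne0$ have total modulus at most
\[
  \rho_{\sqrt{20}}(L)-1\le2^{-\sigma^2/(20\tau^2)}\le N^{-3}.
\]
Likewise $\vartheta(0)/\det L=\rho_1(L)\in[1,1+N^{-3}]$. The term $\xi=0$ is present exactly when $B\in\Delta_0$. Taking $N$-th powers gives both assertions.
\end{proof}

The next two claims prepare for Lemma~\ref{lem:discretize}.

\begin{claim}\label{cl:sumB}
$\sum_{B\in\Delta\setminus\{0\}}7^{N\rk B}\det(I+B^2)^{-N/4}\le e^{-N}$.
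\end{claim}
\begin{proof}
Fix a primitive $P\subset L$ of rank $k\ge1$. Consider the $B\in\Delta$ with range $\Span(P)$, viewed as elements of $\Sym_k$. By Claim~\ref{cl:separated}, the operator norm balls of radius $1$ around them are disjoint. Each ball contains a cube of side $2/k$, so it has volume at least $N^{-nk}$.

If $\|S-B\|\le1$ then the ordered eigenvalues of $S$ and $B$ differ by at most $1$, and so $\det(I+S^2)\le3^k\det(I+B^2)$. By Claim~\ref{cl:hua}(i), the sum of $\det(I+B^2)^{-N/8}$ over these $B$ is therefore at most
\[
  3^{kN/8}N^{nk}K_k(N/4)\le3^{kN/8}N^{nk}.
\]
In addition, $\det(I+B^2)^{-N/8}\le(\det P)^{-N/2}$ by Claim~\ref{cl:separated}. Summing over $P$ with Claim~\ref{cl:count} bounds the total by
\[
  \sum_{k\ge1}\big(7^N3^{N/8}N^{2n}\sigma^{-N/2}\big)^k\le e^{-N}.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:perturb}
If $H\in\B$ and $B\in\Sym_n$ has rank $k$, then $|\hat p(B+H)|\le7^{kN}\det(I+B^2)^{-N/4}|\hat p(H)|$.
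\end{claim}
\begin{proof}
Write $H$ in blocks with respect to the range and the kernel of $B$, and regard $B$ as a $k\times k$ matrix. Put $G:=I-iH_{11}+H_{12}(I-iH_{22})^{-1}H_{21}$. Taking Schur complements,
\[
  \frac{\det(I-iH-iB)}{\det(I-iH)}=\frac{\det(G-iB)}{\det G}.
\]
We have $\|G-I\|\le6$, so $|\det G|\le7^k$. The Hermitian part of $G-iB$ is at least $I$, so $\|(G-iB)^{-1}\|\le1$. Hence $(G-iB)^{-1}(I-iB)=I+(G-iB)^{-1}(I-G)$ has norm at most $7$, and $|\det(I-iB)|\le7^k|\det(G-iB)|$. The displayed ratio thus has modulus at least $7^{-2k}\det(I+B^2)^{1/2}$. Raise this to the power $-N/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:discretize}]
The second assertion follows from the two claims. For the first, put $\kappa:=N-(n+1)/2\ge N/2$. By \eqref{eq:gamma},
\[
  \frac{\big|\int p(W)^2e^{-\pi i\tr(BW)}dW\big|}{\int p^2}=\det(I+B^2/4)^{-\kappa/2}\le4^{N\rk B/4}\det(I+B^2)^{-N/4}.
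\]
The function $W\mapsto\det\Lambda\sum_{W'\in\Lambda}p(W+W')^2$ is continuous and $\Lambda$-periodic. Its Fourier coefficients are the integrals in the numerator above, for $B\in\Delta_0$. By Claim~\ref{cl:sumB}, those with $B\ne0$ have total modulus at most $e^{-N}\int p^2$. Evaluating the Fourier series at $W=0$ gives \eqref{eq:riemann}.
\end{proof}

\subsection{Bounding the Fourier transform far from $\Delta$}

We turn to Lemma~\ref{lem:far}. Equip $\R^n\oplus\R^n$ with the symplectic form $\omega((w,z),(w',z')):=\ip{w,z'}-\ip{w',z}$, and let $\LL:=L^*\oplus L$. For a sublattice $M\subset\LL$ and $H\in\Sym_n$ put
\[
  M_H:=\{(w,z-Hw):(w,z)\in M\}.
\]
This shear preserves $\omega$ and volume. So $\omega$ is integral on $\LL_H$ and $\det\LL_H=1$. It follows that the isometry $(w,z)\mapsto(z,-w)$ maps $\LL_H$ onto its dual. A sublattice is \emph{isotropic} if $\omega$ vanishes on it, and its rank is then at most $n$.

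\begin{claim}\label{cl:weyl}
$|\psi(H)|^2\le2^{-n/2}\rho_{\sqrt2}(\LL_H)/\det L$.
\end{claim}
\begin{proof}
Expand the square, write the two summation variables as $v+w$ and $v$, and apply Poisson summation in $v$:
\begin{align*}
  |\vartheta(H)|^2&=\sum_{w\in L^*}e^{-\pi\|w\|^2/2}\sum_{v\in L^*}e^{-2\pi\|v+w/2\|^2+2\pi i\ip{v+w/2,Hw}}\\
  &=2^{-n/2}\det L\sum_{w\in L^*}\sum_{z\in L}(-1)^{\ip{w,z}}e^{-\pi\|w\|^2/2-\pi\|z-Hw\|^2/2}.
\end{align*}
Now discard the signs and use $\vartheta(0)\ge\det L$.
\end{proof}

In the next claim it is essential that the loss is a constant close to $1$ when $k=0$.

\begin{claim}\label{cl:isotropic}
For every $H$ there are $0\le k\le n$ and a primitive isotropic sublattice $M\subset\LL$ of rank $n-k$ such that
\[
  |\psi(H)|^2\le\frac{1.1\,(3\tau)^{4k}}{\det L\cdot\det M_H}.
\]
\end{claim}
\begin{proof}
Among all sublattices of $\LL_H$, including $\{0\}$, choose $A=M_H$ minimizing $(3\tau)^{\rk A}\det A$. It is primitive. Comparison with larger sublattices shows that $\LL_H/A$ is $(3\tau)^{-1}$-sparse. Comparison with smaller ones shows that
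\begin{equation}\label{eq:quotients}
  \det(A/A')\le(3\tau)^{-\rk(A/A')}\quad\text{for every primitive }A'\subset A .
\end{equation}
By \eqref{eq:duality}, this says that $A^*$ is $3\tau$-sparse.

Let $A'$ be the radical of $\omega$ on $A$. Projecting $A$ orthogonally to $A'$ does not change the values of $\omega$, so $\omega$ is integral and nondegenerate on $A/A'$. Since $|\omega(x,y)|\le\|x\|\|y\|$, the determinant of its matrix in a basis of $A/A'$ has modulus at most $\det(A/A')^2$. This determinant is a nonzero integer, so $\det(A/A')\ge1$. By \eqref{eq:quotients} we get $A'=A$. Thus $A$ is isotropic, say of rank $n-k$.

Let $A^\omega\supset A$ consist of the vectors of $\LL_H$ which are $\omega$-orthogonal to $A$. It has rank $n+k$. The isometry of $\LL_H$ with its dual identifies $\LL_H/A^\omega$ with $A^*$. Hence, by \eqref{eq:rho},
\[
  \rho_{\sqrt2}(\LL_H)\le\rho_{\sqrt2}(A)\,\rho_{\sqrt2}(A^\omega/A)\,\rho_{\sqrt2}(A^*)
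  \le\frac{2^{n/2}}{\det A}\,\rho_{\sqrt2}(A^*)^2\,\rho_{\sqrt2}(A^\omega/A).
\]
Corollary~\ref{cor:mass} gives $\rho_{\sqrt2}(A^*)^2\le(1+2^{-9/2})^2\le1.1$. The last factor equals $1$ if $k=0$. If $k\ge1$ the corollary bounds it by $\frac32(3\sqrt2\,\tau^2)^{2k}\le(3\tau)^{4k}$. Claim~\ref{cl:weyl} completes the proof.
\end{proof}

We now sort the primitive isotropic sublattices $M\subset\LL$. Let $D\subset L^*$ be the projection of $M$ to the first summand, and let $Z:=\{z\in L:(0,z)\in M\}$. We call $(D,Z)$ the \emph{type} of $M$. Define
\[
  P:=L\cap D^\perp,\qquad\bar D:=L^*\cap P^\perp,\qquad q:=[\bar D:D].
\]
The sublattice $Z$ is primitive, and isotropy gives $Z\subset P$. Let $r$, $m$ and $j$ be the ranks of $D$, $P$ and $Z$. Then $r=n-m$, and $M$ has rank $n-k$ with $k=m-j$. By \eqref{eq:duality}, $\det\bar D=\det P/\det L$.

\begin{claim}\label{cl:unfold}
With $M$ ranging over the primitive isotropic sublattices of a given type,
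\[
  \sum_M\int_\TT(\det L\cdot\det M_H)^{-N}dH\le2^n(\det L)^j\,(q\det P\det Z)^{n+1-N}N^{mn/2}K .
\]
\end{claim}
\begin{proof}
Let $V:=\Span(D)$ and let $\Pi$ be the orthogonal projection to $Z^\perp$. We have an orthogonal decomposition $Z^\perp=V\oplus V'$, where $V':=\Span(\Pi P)$ has dimension $k$. Also $\Pi L\cap V'=\Pi P$.

Let $\mathcal V$ be the space of linear maps $\Theta:V\to Z^\perp$ whose $V$-component is symmetric. In orthonormal bases, $\Theta$ consists of a block $S\in\Sym_r$ and a $k\times r$ block $U$. We give $\mathcal V$ the measure $dS\,dU$ and put
\[
  g(\Theta):=\det(I+\Theta^t\Theta)^{-N/2}=\det(I+S^2+U^tU)^{-N/2},\qquad
  \Psi:=\{\Theta\in\mathcal V:\Theta D\subset\Pi L\}.
\]
The map $H\mapsto\Pi H|_V$ takes $\Sym_n$ onto $\mathcal V$, and takes $\Delta$ into the discrete group $\Psi$. So $\Psi$ is a lattice of full rank, and we obtain a surjective homomorphism of tori $\TT\to\mathcal V/\Psi$.

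For $M$ of type $(D,Z)$, the rule $\Theta_Mw:=\Pi z$ for $(w,z)\in M$ defines a linear map. It lies in $\Psi$ by isotropy, and it determines $M$ because $Z$ is primitive. The quotient of $M_H$ by $\{0\}\oplus Z$ is the graph of $\Theta_M-\Pi H|_V$ over $D$. Since $\det L\cdot\det D=q\det P$, we get
\[
  (\det L\cdot\det M_H)^{-N}=(q\det P\det Z)^{-N}g(\Theta_M-\Pi H|_V).
\]
Enlarge the sum over $M$ to a sum over all of $\Psi$ and integrate over $\TT$. The left-hand side of the claim is then at most
\begin{equation}\label{eq:unfold}
  (q\det P\det Z)^{-N}\,\frac{\vol(\TT)}{\vol(\mathcal V/\Psi)}\int_{\mathcal V}g .
\end{equation}

It remains to bound the covolume of $\Psi$ from below. Let $\Psi_1:=\{\Theta\in\mathcal V:\Theta\bar D\subset\Pi L\}$. The group $\Psi/\Psi_1$ embeds in $\mathrm{Hom}(D,\Pi L)/\mathrm{Hom}(\bar D,\Pi L)$, so its order is at most $q^n$. The blocks $S$ of the elements of $\Psi_1$ are integral symmetric forms on $\bar D$, and the lattice of all such forms has covolume $(\det\bar D)^{-(r+1)}$. The elements of $\Psi_1$ with $S=0$ form $\mathrm{Hom}(\bar D,\Pi P)$, which has covolume $(\det P/\det Z)^r(\det\bar D)^{-k}$. Therefore
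\[
  \frac{\vol(\TT)}{\vol(\mathcal V/\Psi)}\le2^n(\det L)^{n+1}q^n\Big(\frac{\det P}{\det L}\Big)^{r+k+1}\Big(\frac{\det Z}{\det P}\Big)^r
  =2^n(\det L)^jq^n(\det P)^{k+1}(\det Z)^r .
\]
Each of $q$, $\det P$ and $\det Z$ is at least $1$. The claim now follows from \eqref{eq:unfold} and Claim~\ref{cl:hua}(ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
By Claim~\ref{cl:isotropic},
\[
  |\hat X(H)|^2\le1.1^N\sum_M(3\tau)^{4N(n-\rk M)}(\det L\cdot\det M_H)^{-N},
\]
where $M$ runs over all primitive isotropic sublattices of $\LL$. We integrate over $\FF$ and split the sum into three parts. We use that $P$ determines $\bar D$, and that $\bar D$ has at most $q^n$ sublattices of index $q$. The latter is clear for prime $q$, and follows in general by passing through a chain of sublattices of prime index.

Suppose first that $m=0$ and $q=1$. Then $M$ is the graph of some $B\in\Delta$, and its term equals $|\hat p(H-B)|^2$. For $H\in\FF$ we have $H-B\notin\B$. By Claim~\ref{cl:hua}(iii), these terms contribute at most
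\[
  1.1^N2^ne^{-N/3}K .
\]

Suppose next that $m=0$ and $q\ge2$. By Claim~\ref{cl:unfold}, these terms contribute at most
\[
  1.1^N2^n\sum_{q\ge2}q^{2n+1-N}K\le1.1^N2^{3n+2-N}K .
\]

Finally, fix $m\ge1$ and $0\le j\le m$, and sum the bound of Claim~\ref{cl:unfold} over types. For a given $P$, the sum of $q^{n+1-N}$ over $D$ is at most $2$. By Claim~\ref{cl:count} and the bound $\det L\le(3\sigma)^n$,
\[
  (\det L)^j\sum_Z(\det Z)^{n+1-N}\le\big((3\sigma)^nN^n\sigma^{n+1-N}\big)^j\le1 .
\]
Apply Claim~\ref{cl:count} to $P$ as well, and recall that $k\le m$. The terms with $m\ge1$ contribute at most
\[
  1.1^N2^{n+1}\sum_{m\ge1}(m+1)\big((3\tau)^{4N}N^{3n/2}\sigma^{n+1-N}\big)^mK\le e^{-N}K,
\]
because $\tau=O(\ell)$ and $\sigma\ge\ell^5$. Since $\frac13-\log1.1>\frac15$ and $n=o(N)$, the three bounds add up to at most $e^{-N/5}K$.
\end{proof}

\subsection{Proof of local limit theorem from auxiliary lemmas}\label{sec:LLTproof}

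The estimate \eqref{eq:riemann} is part of Lemma~\ref{lem:discretize}, so only \eqref{eq:LLT} remains. By Claim~\ref{cl:hua}(i), $\hat p$ is integrable. Let $F(H):=\sum_{B\in\Delta_0}\hat p(H+B)$ be its periodization. By Fourier inversion, the Fourier coefficients of $F$ are
\[
  \frac1{\vol(\TT)}\int_\TT F(H)e^{-\pi i\tr(HW)}dH=\frac{2^np(W)}{\vol(\TT)}=\det\Lambda\cdot p(W)\qquad(W\in\Lambda).
\]
Those of $\hat X$ are $\Pr[X=W]$. By Parseval's identity, \eqref{eq:LLT} is equivalent to
\begin{equation}\label{eq:parseval}
  \int_\TT|\hat X-F|^2\le\frac1N\int_\TT|F|^2 .
\end{equation}
Parseval's identity, together with \eqref{eq:riemann} and \eqref{eq:K}, also gives $\int_\TT|F|^2=(1+O(e^{-N}))K$.

On $\B$ we have $F=(1+O(e^{-N}))\hat p$ by Lemma~\ref{lem:discretize}. Combined with Lemma~\ref{lem:near}, this gives $\int_\B|\hat X-F|^2=O(N^{-4})K$. Combined with Claim~\ref{cl:hua}(iii), it gives $\int_\B|F|^2=(1+O(e^{-N/3}))K$, and hence
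\[
  \int_{\TT\setminus\B}|F|^2=O(e^{-N/3})K .
\]
Lemmas~\ref{lem:near} and~\ref{lem:far} give
\[
  \int_{\TT\setminus\B}|\hat X|^2\le(2^ne^{-2N}+e^{-N/5})K .
\]
So the left-hand side of \eqref{eq:parseval} is $O(N^{-4})K$. This proves Theorem~\ref{thm:LLT}.\qed

\subsection{A nearly symmetric mixture of Wishart densities}

From now on $N=\lceil n\ell^4\rceil$. This subsection involves no lattices. Set
\[
  \nu:=N-n-1,\qquad h:=\lceil3\ell\rceil,\qquad R:=201h,\qquad\delta:=\frac1{4R},\qquad\eta:=\frac\delta{20}.
\]
Both $\delta$ and $\eta$ have order $1/\ell$. For $Y,E\in\Sym_n$ define
\[
  w_Y(E):=\det(I+E)^\nu e^{-N\tr(YE)}
\]
if $I+E$ is positive definite, and $w_Y(E):=0$ otherwise. For positive definite $Y$ this is a multiple of $p^2$, after an affine change of variables. We show that some mixture of these weights is even up to a constant factor.

\begin{lemma}[Symmetrization]\label{lem:symmetric}
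There is a finite nonzero positive measure $\mu$ on $\{Y\in\Sym_n:\|Y-I\|\le\eta\}$ such that $w(E):=\int w_Y(E)\,d\mu(Y)$ satisfies
\[
  w(E)\le4\,w(-E)\quad\text{whenever }\|E\|\le\delta .
\]
\end{lemma}

\begin{claim}\label{cl:moments}
There are $J\le2h+2$ pairs of real numbers $c_j\in[-R,R]$ and $\nu_j\ge n$ such that
\[
  \sum_j\nu_jc_j^2\le\frac N{100}\qquad\text{and}\qquad\sum_j\nu_jc_j^k=\nu\quad\text{for all odd $k$ with }3\le k\le h+2 .
\]
\end{claim}
\begin{proof}
Let $f$ be an odd real polynomial of degree at most $h$ with $|f|\le1$ on $[-R,R]$. Bernstein's inequality states that $|f'(x)|\le h/\sqrt{R^2-x^2}$ for $|x|<R$, and so $|f(1)|\le1/200$.

Consider the compact, centrally symmetric curve $c\mapsto(c^k)_{k\le h,\,k\text{ odd}}$ with $|c|\le R$. By the preceding bound, no hyperplane strictly separates it from the point $(200,\ldots,200)$. So this point lies in its convex hull. Carath\'eodory's theorem now gives at most $h+1$ points $c_j\in[-R,R]$ and weights $a_j\ge0$ with $\sum_ja_j\le1/200$ and $\sum_ja_jc_j^k=1$ for all odd $k\le h$. We may discard any $c_j$ which equals $0$.

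Give $c_j$ the weight $\nu_j:=\nu a_j/c_j^2+n$, and add the points $-c_j$, each with weight $n$. The odd moments are then as required. The second moment is at most $\nu/200+2(h+1)nR^2$, which is at most $N/100$ since $n\ell^3=o(N)$.
\end{proof}

For real $\alpha\ge n$, let $S(\alpha)$ be a random positive definite matrix with density proportional to $(\det S)^{\alpha-(n+1)/2}e^{-\tr S}$. By \eqref{eq:gamma},
\begin{equation}\label{eq:laplace}
  \Ex e^{-\tr(GS(\alpha))}=\det(I+G)^{-\alpha}\quad\text{whenever }I+G\succ0 .
\end{equation}
In particular $\Ex e^{\theta(\ip{u,S(\alpha)u}-\alpha)}\le e^{\alpha\theta^2}$ for unit vectors $u$ and $|\theta|\le\frac12$. Taking $\theta=\pm\frac12\sqrt{n/\alpha}$, Fact~\ref{fact:net} and Jensen's inequality give the familiar bound
\begin{equation}\label{eq:wishartnorm}
  \Ex\|S(\alpha)-\alpha I\|=O(\sqrt{n\alpha}).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:symmetric}]
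Take $c_j$ and $\nu_j$ from Claim~\ref{cl:moments}. Let the $S_j$ be independent, with $S_j$ distributed as $S(\nu_j)$, and put
\[
  Y:=\frac\nu NI+\frac1N\sum_jc_j(S_j-\nu_jI).
\]
Let $\mu$ be the restriction of the law of $Y$ to the set $\|Y-I\|\le\eta$. Fix $E$ with $\|E\|\le\delta$, so that $\|c_jE\|\le\frac14$ for all $j$.

We first consider the unrestricted average $\tilde w(E):=\Ex w_Y(E)$. By \eqref{eq:laplace},
\begin{align*}
  \log\tilde w(E)&=\nu\tr\big(\log(I+E)-E\big)-\sum_j\nu_j\tr\big(\log(I+c_jE)-c_jE\big)\\
  &=\sum_{k\ge2}\frac{(-1)^{k-1}}k\Big(\nu-\sum_j\nu_jc_j^k\Big)\tr(E^k).
\end{align*}
The odd terms with $k\le h+2$ vanish. The $k$-th term has modulus at most $2NR^k\cdot n\delta^k=2Nn4^{-k}$. Since $Nn4^{-h}=o(1)$, we obtain
\begin{equation}\label{eq:even}
  \tilde w(E)\le2\,\tilde w(-E).
\end{equation}

Next, $w(E)/\tilde w(E)$ is the probability that $\|Y-I\|\le\eta$ after the joint law of the $S_j$ is reweighted in proportion to $e^{-N\tr(YE)}$. Under the reweighted law, $S_j$ is distributed as $G_j^{1/2}S(\nu_j)G_j^{1/2}$, where $G_j:=(I+c_jE)^{-1}$. We have $\|G_j\|\le2$ and $\|G_j-I\|\le2|c_j|\delta$. By \eqref{eq:wishartnorm} and the Cauchy--Schwarz inequality, the reweighted expectation of $\|Y-I\|$ is at most
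\[
  \frac{n+1}N+\frac1N\sum_j|c_j|\big(O(\sqrt{n\nu_j})+2\nu_j|c_j|\delta\big)
  \le O\Big(\sqrt{\frac{nJ}N}\Big)+\frac\delta{50}=O(\ell^{-3/2})+\frac{2\eta}5\le\frac\eta2 .
\]
Markov's inequality gives $\frac12\tilde w(E)\le w(E)\le\tilde w(E)$. In particular $\mu\ne0$. Applying these inequalities to $E$ and $-E$, the lemma follows from \eqref{eq:even}.
\end{proof}

\subsection{Proof of main theorem from the local limit theorem}

We begin with the first part of Theorem~\ref{thm:main}. Let $L\subset\R^n$ be integral and $\sqrt T$-sparse, with $\det L\le(2T)^{n/2}$. Put
\[
  a:=\frac N{2\pi},\qquad L_0:=(2a)^{-1/2}L,\qquad\sigma:=\sqrt{\frac T{4a}}\ge\ell^5 .
\]
Then $L_0$ is $\sqrt2\sigma$-sparse and $\det L_0\le(2\sigma)^n$. Let $\Lambda$ be the lattice of symmetric matrices attached to $L_0$. Since $L$ is integral, $2aI\in\Lambda$. Consequently the set
\[
  \EE:=\{E\in\Sym_n:a(I+E)\in\Lambda\}
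\]
satisfies $\EE=-\EE$. Call $E\in\EE$ \emph{good} if $\|E\|\le\delta$ and $a(I+E)$ is a sum of $N$ matrices $vv^t$ with $v\in L_0^*$. Call it \emph{bad} otherwise.

\begin{claim}\label{cl:bad}
If $\|Y-I\|\le\eta$, then $\sum_{E\text{ bad}}w_Y(E)\le\frac1{10}\sum_{E\in\EE}w_Y(E)$.
\end{claim}
\begin{proof}
Suppose at first only that $\frac12I\preceq Y\preceq2I$. The lattice $Y^{-1/2}L_0$ is $\sigma$-sparse and has determinant at most $(3\sigma)^n$, so Theorem~\ref{thm:LLT} applies to it. Its dual is $Y^{1/2}L_0^*$. Its lattice of symmetric matrices consists of the $W=aY^{1/2}(I+E)Y^{1/2}$ with $E\in\EE$. As a function of $E$, the value $p(W)^2$ is proportional to $w_Y(E)$. Thus \eqref{eq:riemann} and \eqref{eq:gamma} give
\begin{equation}\label{eq:partition}
  \sum_{E\in\EE}w_Y(E)=(1+O(e^{-N}))\,b\,e^{N\tr Y}(\det Y)^{-\kappa},
\end{equation}
where $\kappa=N-(n+1)/2$ and $b>0$ does not depend on $Y$.

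Now let $\|Y-I\|\le\eta$, and choose $E\in\EE$ at random with probability proportional to $w_Y(E)$. If $a(I+E)$ is not a sum of the required kind, then $\Pr[X=W]=0$ for the corresponding $W$. By \eqref{eq:LLT}, such $E$ have total probability at most $1/N$.

It remains to bound $\|E\|$. Let $u$ be a unit vector, let $\theta=\pm\eta$ and put $y:=\ip{u,Y^{-1}u}$. Then $|y-1|\le2\eta$ and $|\kappa y-N|\le3\eta N$. Applying \eqref{eq:partition} to $Y$ and to $Y-\theta uu^t$,
\[
  \Ex e^{N\theta\ip{u,Eu}}\le2e^{-N\theta}(1-\theta y)^{-\kappa}\le2\exp\big(\theta(\kappa y-N)+\kappa\theta^2y^2\big)\le2e^{5N\eta^2}.
\]
So $|\ip{u,Eu}|$ exceeds $\delta/2=10\eta$ with probability at most $4e^{-5N\eta^2}$. By Fact~\ref{fact:net}, $\|E\|>\delta$ has probability at most $4\cdot9^ne^{-5N\eta^2}$. This is $o(1)$, since $N\eta^2$ has order $n\ell^2$.
\end{proof}

Integrate Claim~\ref{cl:bad} against the measure $\mu$ of Lemma~\ref{lem:symmetric}. The total weight $\Omega:=\sum_{E\in\EE}w(E)$ is finite and positive by \eqref{eq:partition}, and the bad matrices have weight at most $\Omega/10$. Suppose that $-E$ is bad for every good $E$. Then Lemma~\ref{lem:symmetric} bounds the weight of the good matrices by $4\Omega/10$. This gives $\Omega\le\Omega/2$, which is absurd.

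Hence $E$ and $-E$ are both good for some $E$. Adding their representations writes $2aI$ as a sum of $2N$ matrices $vv^t$ with $v\in L_0^*=\sqrt{2a}\,L^*$. Dividing by $2a$ solves \eqref{eq:problem} with $k=2N$. This proves the first part of Theorem~\ref{thm:main}.

For the second part we remove squares one at a time until the first part applies.

\begin{claim}\label{cl:reduce}
Let $L\subset\R^n$ be integral and $\sqrt T$-sparse, with $\det L>(2T)^{n/2}$. Then there is a nonzero $v\in L^*$ such that $L$, equipped with the form $\|x\|^2-\ip{v,x}^2$, is again a positive definite, integral and $\sqrt T$-sparse lattice.
\end{claim}
\begin{proof}
Choose a sublattice $M\subset L$ minimizing $(2T)^{-\rk M/2}\det M$. It is primitive. It differs from $L$, since $\{0\}$ gives a smaller value than $L$ does. By minimality $L/M$ is $\sqrt{2T}$-sparse. By \eqref{eq:duality} and \eqref{eq:minkowski}, there is a nonzero $v\in L^*\cap M^\perp$ with $\|v\|^2\le n/(2T)\le\frac12$.

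The new form is integral, and the new lattice is isometric to $(I-vv^t)^{1/2}L$. The map $(I-vv^t)^{1/2}$ fixes $M$, preserves $M^\perp$, and shrinks lengths by a factor of at most $\sqrt2$. So in the new lattice both $M$ and the quotient by $M$ are $\sqrt T$-sparse. Now apply Claim~\ref{cl:extension}.
\end{proof}

Fix a basis of $L$. Each application of Claim~\ref{cl:reduce} lowers the trace of the Gram matrix by at least $1$. After finitely many steps we therefore reach a lattice to which the first part applies. Adding back the removed squares solves \eqref{eq:problem} for $L$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Summary and open problems}\label{sec:summary}

The scale needed to give every integral lattice of rank $n$ integer coordinates is $n^{1+o(1)}$, and the minimum which forces a form in $n$ variables to be a sum of squares is $n^{2+o(1)}$. In both problems a power of $\log n$ separates the upper and lower bounds. In particular, we do not know whether $\phi(s)\ge cs$ for some $c>0$. Our argument loses logarithms in the reverse Minkowski theorem, in the count of sublattices and in the symmetrization.

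Another question concerns counting. The local limit theorem of \cite{KLP} holds pointwise and so yields asymptotic enumeration. Ours holds only in mean square. Is $\Pr[X=W]=(1+o(1))\det\Lambda\cdot p(W)$ for every $W\in\Lambda$ close to the mean, when $N=n^{1+o(1)}$? This would give an asymptotic formula for the number of solutions of \eqref{eq:problem}, uniformly in the rank.

Finally, the proof does not produce the embedding. It would be interesting to know whether coordinates at scale $n^{1+o(1)}$ can be found in time $2^{O(n)}$ times a polynomial in the size of the input.

\end{document}
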